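\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{geometry}
\usepackage{mathpazo}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tb}{t_{\mathrm b}}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}

\title{Susceptibility, percolation and freezing in Achlioptas processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Achlioptas processes in which the new edge is selected according to the sizes of the components of the proposed vertices. Riordan and Warnke conjectured that, for every such rule, a giant component appears as soon as the susceptibility diverges. We prove this conjecture for the product rule and the sum rule, and we disprove it in general. The counterexample chooses between two edges and freezes part of the components at every scale. It stays critical, with no giant component, during a whole interval of time.
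\end{abstract}

\section{Introduction}

An \textit{Achlioptas process} is a variant of the Erd\H{o}s--R\'enyi random graph process in which two random edges are proposed at each step and a rule decides which one is added. In the classical process the phase transition can be located in two ways: the \textit{susceptibility} (the mean size of the component of a uniform vertex) diverges after about $n/2$ steps, and a giant component emerges at the same moment. A suitable rule can delay the giant component \cite{BF}. The two descriptions of the transition still agree for \textit{bounded-size} rules, which treat all large components alike \cite{BK,SW}, and these rules have the critical exponents of the classical model \cite{RWbounded}.

Much less is known about other rules. The best known is the \textit{product rule}, for which the simulations of Achlioptas, D'Souza and Spencer \cite{ADS} suggested a discontinuous, or ``explosive'', transition. Riordan and Warnke \cite{RWcont} proved that no such discontinuity occurs. In \cite{RWsub} they described the process up to the time at which the susceptibility diverges. Our question is whether this time is the percolation threshold.

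Let us define the model. Fix $\ell\geq2$ and start from $n$ isolated vertices. At each step, $\ell$ independent uniform vertices $v_1,\ldots,v_\ell$ are drawn, and we write $c_1,\ldots,c_\ell$ for the sizes of their components. A \textit{size rule} is a map which associates to $(c_1,\ldots,c_\ell)$ two distinct indices $i,j$, and the edge $v_iv_j$ is then added (loops and multiple edges are allowed). The map depends neither on $n$ nor on the step. The rule has \textit{$r$ edges} if $\ell=2r$ and it always selects one of $v_1v_2,\ldots,v_{2r-1}v_{2r}$; Achlioptas' original setting is $r=2$. Here are the standard examples, with ties broken in any fixed way.
\begin{itemize}
\item The \textit{product rule} and the \textit{sum rule} select, among $r\geq2$ edges, the one which minimizes the product, respectively the sum, of the two sizes.
\item The rule of da Costa, Dorogovtsev, Goltsev and Mendes \cite{CDGM} splits $\ell\geq4$ vertices into two equal groups and joins the smallest component of each group.
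\item The rule of Friedman and Landsberg \cite{FL} joins the two smallest of three components.
\end{itemize}
After $\lfloor tn\rfloor$ steps, let $N_k(t)$ and $N_{\geq k}(t)$ be the numbers of vertices in components of size $k$ and of size at least $k$. Let $L(t)$ be the size of the largest component and $S(t):=\frac1n\sum_kkN_k(t)$ the susceptibility. We write \textit{whp} for ``with probability tending to $1$ as $n\to\infty$''.

Riordan and Warnke \cite{RWsub} showed that every size rule has a \textit{blow-up time} $\tb$: in probability, $S(t)$ has a finite limit for $t<\tb$ and tends to infinity for $t>\tb$. Since $L^2\leq nS$, there is no giant component before $\tb$. They conjectured that there is always one just after, that is, for every size rule,
\begin{equation}\label{conj}
\forall t>\tb,\qquad \lim_{\delta\to0}\ \liminf_{n\to\infty}\ \P\big(L(t)\geq\delta n\big)=1.
\end{equation}
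They verified \eqref{conj} for bounded-size rules and for certain rules which favour large components, and they showed that it can fail outside the class of size rules, when the rule is allowed to depend on $n$. To our knowledge the conjecture has remained open, both in general and for the product and sum rules.

We settle both questions, and the answers are opposite. Call a size rule \textit{reluctant} if $\ell\geq3$ and, for some constant $C$, the two selected sizes $a,b$ always satisfy
\begin{equation}\label{reluctant}
ab\leq C\,(c_1\cdots c_\ell)^{2/\ell}.
\end{equation}
All the examples above except the sum rule are reluctant, with $C=1$.

\begin{theorem}\label{thm true}
Consider a reluctant rule, or the sum rule with $r\geq2$ edges. For every $t>\tb$ there exists $\delta>0$ such that $L(t)\geq\delta n$ whp.
\end{theorem}

\noindent In particular the product rule has a sharp percolation threshold, equal to $\tb$. In general, however, the conjecture is false, even in Achlioptas' original setting.

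\begin{theorem}\label{thm false}
There exist a size rule with two edges and constants $\delta,C>0$ such that, for every $k\geq1$,
$$N_{\geq k}(\tb+\delta)\leq Ck^{-1/3}n\qquad\text{whp}.$$
Consequently, for all $t\in(\tb,\tb+\delta]$ we have $S(t)\to\infty$ and $L(t)/n\to0$ in probability.
\end{theorem}

This is a form of self-organized criticality, and the idea comes from Viau's study \cite{Viau} of the frozen Erd\H{o}s--R\'enyi graph of Contat and Curien \cite{CC}. There, stopping the growth of certain components keeps the rest of the graph critical. The unfrozen part is a random forest described by a single parameter, which is controlled through its compensator and through a Lyapunov function. (Other freezing mechanisms with a similar effect are studied in \cite{AldousFrozen,Rath,MN,RSY}.) We follow this plan, but an Achlioptas process has to add an edge at every step, so it cannot keep many very large components apart (Lemma \ref{lem keg}). Our rule therefore freezes a fixed proportion of the mass at every scale, and whether a component is frozen is read from its size.

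The proof of Theorem \ref{thm true} also gives information at the critical point. For the product rule, the limit of $N_{\geq k}(\tb)/n$ exceeds $k^{-1/3}$ for infinitely many $k$ (Corollary \ref{cor exponents}), whereas it is of order $k^{-1/2}$ for the Erd\H{o}s--R\'enyi graph. The two models are thus in different universality classes. We do not identify the exponents of the product rule, nor do we prove that $L(t)/n$ converges for $t>\tb$.

Section \ref{sec prelim} gathers background on size rules. Theorem \ref{thm true} is proved in Section \ref{sec true} and Theorem \ref{thm false} in Section \ref{sec false}. Section \ref{sec appli} contains applications to critical exponents and to Smoluchowski's equation.

\section{Preliminaries}\label{sec prelim}

\subsection{Background on the subcritical phase}

The only external result on size rules that we need is the following part of \cite[Theorem~1]{RWsub}.

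\begin{theorem}[Riordan--Warnke]\label{thm RW}
For every size rule there exist $\tb\in(0,1]$ and probability vectors $\rho(t)=(\rho_k(t))_{k\geq1}$, $0\leq t<\tb$, with the following properties. If $t>\tb$, then $S(t)\to\infty$ in probability. If $t<\tb$, then in probability
$$N_k(t)/n\to\rho_k(t)\qquad\text{and}\qquad S(t)\to s(t):=\sum_kk\rho_k(t),$$
and there exist $c,C>0$ such that $\rho_k(u)\leq Ce^{-ck}$ for all $u\leq t$ and $k\geq1$.
\end{theorem}

Given a probability vector $\rho$, let $c_1,\ldots,c_\ell$ be independent with law $\rho$ and let $a,b$ be the sizes selected by the rule. For a function $\varphi$ on the positive integers, set $\Delta\varphi(a,b):=\varphi(a+b)-\varphi(a)-\varphi(b)$ and
$$\langle\varphi,\rho\rangle:=\sum_k\frac{\varphi(k)}k\rho_k,\qquad \A\varphi(\rho):=\E[\Delta\varphi(a,b)].$$
If $\rho^n(t):=(N_k(t)/n)_{k\geq1}$, then $n\langle\varphi,\rho^n(t)\rangle$ is the sum of $\varphi$ over the component sizes.

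Suppose that $\varphi(k)/k$ is constant for $k\geq M$. Then one step changes this sum by a bounded amount, whose conditional mean is $\A\varphi(\rho^n)+O(1/n)$. The error comes from the steps at which two of the vertices lie in the same component of size less than $M$. By Doob's inequality the process stays close to its compensator:
\begin{equation}\label{compensator}
\langle\varphi,\rho^n(t)\rangle=\langle\varphi,\rho^n(0)\rangle+\int_0^t\A\varphi(\rho^n(u))\,du+o(1),
\end{equation}
where the error tends to $0$ in probability, uniformly on bounded time intervals.

\begin{lemma}\label{lem ode}
If $\varphi$ has at most polynomial growth, then $t\mapsto\langle\varphi,\rho(t)\rangle$ is continuously differentiable on $[0,\tb)$, with derivative $\A\varphi(\rho(t))$. Moreover $s(t)\to\infty$ as $t\uparrow\tb$.
\end{lemma}

\begin{proof}
One step changes $N_k$ by at most $2k$, so $\rho_k$ is Lipschitz. For $t<\tb$, Scheff\'e's lemma shows that $\rho^n(t)\to\rho(t)$ in total variation, in probability. We can thus pass to the limit in \eqref{compensator} when $\varphi$ has finite support. The general case and the continuity of $\A\varphi(\rho(t))$ follow from the exponential bound by dominated convergence.

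The function $s$ is non-decreasing. Suppose that $s\leq x$ on $[0,\tb)$, so that $S(\tb-\epsilon)\leq x+1$ whp. The increments of $S$ are non-negative, with conditional mean at most $\ell^2S^2/n$. Stopping when $S$ reaches $x+2$ and using Markov's inequality, we get
$$\P\big(S(\tb+\epsilon)\geq x+2\big)\leq2\epsilon\ell^2(x+2)^2+o(1).$$
For small $\epsilon$ this contradicts Theorem \ref{thm RW}.
\end{proof}

The tails $y_k(t):=\sum_{j\geq k}\rho_j(t)$ are non-decreasing in $t$, and we set $y_k:=\lim_{t\uparrow\tb}y_k(t)$. Since one step changes $N_{\geq k}$ by at most $2k$, we have $N_{\geq k}(\tb)/n\to y_k$ in probability. Lemma \ref{lem ode} gives
\begin{equation}\label{sum y}
\sum_{k\geq1}y_k=\infty,
\end{equation}
and in particular every $y_k$ is positive.

\subsection{A criterion for percolation}

The next lemma is a version of the ``powder keg'' argument of \cite{FL} and \cite{RWcont}. We include its short proof.

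\begin{lemma}\label{lem keg}
Fix $t\geq0$, $k\geq1$ and $\alpha>0$. For any size rule, if $N_{\geq k}(t)\geq\alpha n$ whp, then
$$L\Big(t+\frac{2^{\ell+2}}{k\alpha^{\ell-1}}\Big)\geq\frac{\alpha n}{2\ell}\qquad\text{whp}.$$
\end{lemma}

\begin{proof}
Let $W$ be the union of the components of size at least $k$ at time $t$, and write $|W|=wn$ with $w\geq\alpha$. It meets at most $wn/k$ components. As long as $L<\alpha n/(2\ell)$, each step has conditional probability at least $(w/2)^\ell$ of drawing $\ell$ vertices of $W$ in distinct components. Such a step decreases the number of components meeting $W$. Over the given time interval, the corresponding binomial variable has mean at least $4wn/k-1$, so it exceeds $wn/k$ whp. Hence $L$ must reach $\alpha n/(2\ell)$.
\end{proof}

We set
$$\Lambda(t):=\sup_{k\geq1}k\,y_k(t)^{\ell-1},\qquad \Lambda:=\sup_{t<\tb}\Lambda(t)=\sup_{k\geq1}k\,y_k^{\ell-1}.$$
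By Lemma \ref{lem keg} applied at time $\tb$ with $\alpha=y_k/2$, \textit{the conclusion of Theorem \ref{thm true} holds for every rule such that $\Lambda=\infty$.}

\section{The case of the product and sum rules}\label{sec true}

Our strategy is to show that these rules cannot make the susceptibility diverge without first putting a lot of mass in large components. For reluctant rules this follows from one differential inequality. The sum rule merges large components more readily, and we will need a criterion adapted to it. In this section the constants $c,C>0$ depend only on the rule.

\subsection{Reluctant rules}

\begin{proposition}\label{prop reluctant}
For a reluctant rule we have $s'(t)\leq C\Lambda(t)s(t)$ for all $t<\tb$. In particular $\Lambda=\infty$.
\end{proposition}

\begin{proof}
Let $p:=2/\ell$ and $\gamma:=1/(\ell-1)$. Since $\ell\geq3$, we have $\gamma<p<1$. Lemma \ref{lem ode} with $\varphi(k)=k^2$, together with \eqref{reluctant} and independence, gives
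$$s'(t)=2\E[ab]\leq C\,\E[c_1^p]^\ell.$$
For $u>0$ we have $\P(c_1>u)\leq\min\big((\Lambda(t)/u)^\gamma,\,s(t)/u\big)$. The two bounds agree at the point $u_*$ given by $u_*^{1-\gamma}=s(t)\Lambda(t)^{-\gamma}$. Using the first one below $u_*$ and the second one above, we obtain
$$\E[c_1^p]=\int_0^\infty pu^{p-1}\P(c_1>u)\,du\leq Cs(t)u_*^{p-1}=C\big(\Lambda(t)s(t)\big)^{1/\ell},$$
because $(1-p)/(1-\gamma)=(\ell-1)/\ell$. This proves the inequality. If $\Lambda$ were finite, $s$ would be bounded on $[0,\tb)$, contradicting Lemma \ref{lem ode}.
\end{proof}

\begin{remark}
The adjacent-edge rule of \cite{DM} joins $v_1$ to whichever of $v_2,v_3$ has the smaller component. It is not reluctant, but splitting the sum at $k=s^2$ gives $s'=2s\sum_ky_k(t)^2\leq C\Lambda(t)s(1+\log s)$. Hence $\Lambda=\infty$, and Theorem \ref{thm true} holds for this rule too.
\end{remark}

\subsection{Growth rates for the sum rule}

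We now consider the sum rule with $r\geq2$ edges, so that $\ell=2r$. Define
$$\chi_k:=\sum_{j\leq k}y_j\qquad\text{and}\qquad g_k:=\chi_k\,y_k^{r-1}.$$
Informally, $g_k$ is the rate at which a component of size $k$ doubles near time $\tb$. We show that a single slow scale would prevent the blow-up.

\begin{lemma}\label{lem g}
We have $g_k\to\infty$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Take $\varphi(a):=(a-2k)_+$, so that $\frac12y_{4k}(t)\leq\langle\varphi,\rho(t)\rangle\leq y_{2k}(t)$. For $b\leq a$ we have $\Delta\varphi(a,b)\leq(b\wedge2k)\mathbf 1_{a+b>2k}$. If the selected edge satisfies $a+b>2k$, then each of the $r$ edges has an endpoint of size larger than $k$. Therefore
$$\A\varphi(\rho(t))\leq2r\,y_k\,\chi_{2k}\,(2y_k)^{r-1}\leq Cg_ky_k.$$
Integrating between $t_0$ and $\tb$ gives
\begin{equation}\label{recursion}
y_{4k}\leq2y_{2k}(t_0)+C(\tb-t_0)g_ky_k.
\end{equation}
Suppose that $g_k\leq x$ for infinitely many $k$, and choose $t_0<\tb$ with $C(\tb-t_0)x\leq1/16$. Whenever $g_k\leq x$, inequality \eqref{recursion} yields
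\begin{equation}\label{alternative}
y_{4k}\leq\max\big(y_k/8,\ 4y_{2k}(t_0)\big).
\end{equation}
If the first term is the maximum, then $g_{4k}\leq x$ because $\chi_{4k}\leq4\chi_k$. Otherwise $g_{4k}\leq16k\,y_{2k}(t_0)$, which is also at most $x$ for large $k$. By induction, \eqref{alternative} holds along a sequence $k_i=4^ik_0$, and so
$$k_{i+1}y_{k_{i+1}}\leq\tfrac12k_iy_{k_i}+16k_i\,y_{2k_i}(t_0).$$
Since $\rho(t_0)$ has an exponential tail, $\sum_ik_iy_{k_i}$ is finite. This contradicts \eqref{sum y}.
\end{proof}

The next lemma uses components which are already large to force smaller ones to merge.

\begin{lemma}\label{lem doubling}
Fix $t\geq0$, $k\geq1$, $\alpha,\beta>0$ and $\theta\in(0,1)$. If $N_{\geq k}(t)\geq\alpha n$ and $N_{\geq4k}(t)\geq\beta n$ whp, then
$$N_{\geq2k}\Big(t+\frac1{(1-\theta)^2k\alpha\beta^{r-1}}\Big)\geq\theta\alpha n\qquad\text{whp}.$$
\end{lemma}

\begin{proof}
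As long as $N_{\geq2k}<\theta\alpha n$, at least $(1-\theta)\alpha n$ vertices lie in components with size in $[k,2k)$. With conditional probability at least $(1-\theta)^2\alpha^2\beta^{r-1}-o(1)$, the first edge joins two distinct such components and every other edge has an endpoint of size at least $4k$. The first edge is then selected, and $N_{\geq2k}$ increases by at least $2k$. By comparison with a binomial variable, whp either the target is reached in the given time or there are at least $\alpha n/(2k)$ such steps, in which case it is reached as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm true}}

By Proposition \ref{prop reluctant} only the sum rule remains, and we may assume that $\Lambda<\infty$. With $\kappa:=1/\ell\leq1/4$, we then have $k^\kappa y_k\to0$. In this proof $k$ ranges over the powers of $2$.

We first choose a starting scale. The sequence $k^{3/4}y_k$ is unbounded, since otherwise $\chi_k=O(k^{1/4})$ and $g_k\to0$. So there are arbitrarily large $k_1$ such that $k^{3/4}y_k\leq k_1^{3/4}y_{k_1}$ for all $k\leq k_1$. Let $k_0$ maximize $k^\kappa y_k$ over $k\geq k_1$, and put $\alpha:=y_{k_0}$. Then
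$$y_k\leq\alpha(k_0/k)^{3/4}\ \text{ for }k\leq k_0,\qquad y_k\leq\alpha(k_0/k)^{\kappa}\ \text{ for }k\geq k_0.$$
Summing over dyadic blocks, we get $\chi_{2^ik_0}\leq C\alpha k_02^{(1-\kappa)i}$ for all $i\geq0$.

Let $G:=\inf_{k\geq k_0}g_k$, fix $\theta\in(2^{-\kappa},1)$, and set
$$\alpha_i:=\tfrac12\theta^i\alpha,\qquad\beta_i:=\tfrac12y_{2^{i+2}k_0},\qquad\text{so that}\qquad\beta_i^{r-1}\geq\frac{cG}{\alpha k_02^{(1-\kappa)i}}.$$
Starting at time $\tb$, we apply Lemma \ref{lem doubling} with $(2^ik_0,\alpha_i,\beta_i)$ for $i=0,\ldots,j-1$. The total time needed is at most
$$\frac CG\sum_{i\geq0}(\theta2^\kappa)^{-i}\leq\frac{C'}G.$$
Thus $N_{\geq2^jk_0}(\tb+C'/G)\geq\alpha_jn$ whp, for every fixed $j$. Since $2\theta^{\ell-1}>1$, the quantity $2^jk_0\alpha_j^{\ell-1}$ tends to infinity with $j$. For $j$ large, Lemma \ref{lem keg} then gives whp a component of size at least $\alpha_jn/(2\ell)$ at time $\tb+2C'/G$. Finally, by Lemma \ref{lem g}, we can make $G$ as large as we wish by increasing $k_1$.\qed

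\section{The case of the frozen rule}\label{sec false}

Here is an outline of the construction. Components smaller than a large constant $K$ merge as in the Erd\H{o}s--R\'enyi graph, and they feed the larger sizes at a bounded rate. Above $K$, the rule lets components merge only when their sizes lie in narrow windows near $K,2K,4K,\ldots$, so that mass travels by successive doublings. At every third doubling, part of it is diverted to a size lying between two windows, where it is frozen.

We show that enough mass survives for the susceptibility to blow up quickly (Lemma \ref{lem H}), and that enough is frozen for the moment of order $1/3$ to stay bounded a little longer (Lemma \ref{lem V}). Pure doubling cascades are classical in coagulation theory \cite{Leyvraz,BW}, and the Riccati inequality of Lemma \ref{lem H} is in the spirit of blow-up proofs for dyadic models of fluids, see \cite{KP}.

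\subsection{Definition of the rule}

Let $K$ be a large integer, and put $K_i:=2^iK$ and $\eta_i:=\frac1{20}\cdot\frac{i+2}{i+3}$. For $i\geq0$ we define the \textit{window} $I_i$ and its \textit{core} $I_i^\circ$ by
$$I_i:=[K_i,(1+\eta_i)K_i],\qquad I_i^\circ:=[K_i,(1+\eta_{i-1})K_i].$$
Notice that
\begin{equation}\label{windows}
I_i\subset[K_i,1.05K_i],\qquad I_i+I_i=I_{i+1}^\circ,\qquad I_i+I_{i+1}\subset[1.5K_{i+1},1.6K_{i+1}].
\end{equation}
A size is \textit{small} if it is less than $K$, and \textit{large} otherwise. The large sizes outside the windows are the \textit{frozen} ones. A pair of sizes is \textit{admissible} in the following three cases:
\begin{itemize}
\item both sizes are small;
\item both lie in the same window;
\item one lies in $I_{3j}$ and the other in $I_{3j+1}$, for some $j\geq0$.
\end{itemize}
The \textit{score} of an edge with sizes $(a,b)$ is $0$ if the pair is admissible. Otherwise it is $1$ if one of the sizes is small, and $a\wedge b$ if both are large. The \textit{frozen rule} selects, among two edges, the one with the smaller score, and the first one in case of a tie.

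Throughout this section, $c,C>0$ are absolute constants; in particular they do not depend on $K$.

Given a probability vector $\rho$, let $v_i$ be the mass of $I_i$, let $m$ be the mass of the large sizes, and let $\pi$ be the probability that an edge is not admissible. An admissible first edge is always selected, and an admissible second edge is selected exactly when the first is not admissible. Hence \textit{an admissible ordered pair $(a,b)$ is selected with probability $(1+\pi)\rho_a\rho_b$}. We set
$$\xi:=\sum_{b<K}b\rho_b,\qquad\sigma:=(1+\pi)\sum_{a,b<K}(a+b)\rho_a\rho_b\mathbf 1_{a+b\geq K},$$
and we write $\sigma^\circ$ for the part of $\sigma$ coming from $a+b\in I_0^\circ$. Finally, for $J\in\{1,2,\ldots\}\cup\{\infty\}$, with $K_\infty:=\infty$, let
$$Z_J:=\sum_{a\geq K}\rho_a\Big(\frac{a\wedge K_{3J}}K\Big)^{1/3},\qquad R_J:=8\xi Z_J+4KZ_J^3.$$
We abbreviate $Z_\infty$ and $R_\infty$ to $Z$ and $R$.

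When neither edge is admissible, the rule is forced to add one anyway. Let $P(a,b)$ be the probability that the selected edge has sizes $(a,b)$ and is not admissible. These forced edges are controlled by $R_J$.

\begin{lemma}\label{lem forced}
For every $\rho$, every $J$ and every large $a$,
$$\sum_b\big(P(a,b)+P(b,a)\big)\,(a\wedge b\wedge K_{3J})\leq R_J\,\rho_a.$$
\end{lemma}

\begin{proof}
If $b$ is small, the other edge must have a large endpoint. Hence $P(a,b)+P(b,a)\leq8m\rho_a\rho_b$, and since $m\leq Z_J$ these terms contribute at most $8\xi Z_J\rho_a$.

If $b$ is large, put $d:=a\wedge b\wedge K_{3J}$. Both endpoints of the other edge have size at least $d$, which by Markov's inequality has probability at most $Z_J^2(K/d)^{2/3}$. The corresponding term is at most $4KZ_J^2\rho_a\rho_b(d/K)^{1/3}$, and these terms sum to at most $4KZ_J^3\rho_a$.
\end{proof}

\subsection{The small components}

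The rule does not distinguish between small sizes. As for the forest part of the frozen Erd\H{o}s--R\'enyi graph \cite{CC,Viau}, their distribution is therefore explicit, and the parameter describing it has a restoring drift.

\begin{lemma}\label{lem small}
For $K$ large and all $t<\tb$, the vector $\rho(t)$ satisfies
$$\xi\leq C\sqrt K,\qquad\sigma\leq C,\qquad\sigma^\circ\geq c\sigma.$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem ode}, for $k<K$,
$$\rho_k'=(1+\pi)k\sum_{i=1}^{k-1}\rho_i\rho_{k-i}-\nu k\rho_k,$$
where $\nu\rho_k$ is the expected number of endpoints of size $k$ on the selected edge. The function $\nu=\nu(t)$ is continuous and does not depend on $k<K$. Counting only admissible edges, we see that $\nu\geq2(1+\pi)(1-m)$.

Set $\tau:=2\int_0^t(1+\pi)$ and $z:=\tau\exp(1-\int_0^t\nu)$, and let $b_k:=k^{k-1}e^{-k}/k!$. We use the classical facts
$$\sum_{k\geq1}b_k=1,\qquad ck^{-3/2}\leq b_k\leq Ck^{-3/2},\qquad k\sum_{i=1}^{k-1}b_ib_{k-i}=2(k-1)b_k.$$
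The system above is triangular, and by the last identity its solution for $t>0$ is
$$\rho_k=b_kz^k/\tau,\qquad k<K.$$
Put $T(z):=\sum_{k<K}b_kz^k=\tau(1-m)$. Then
$$\frac{z'}z=\frac{\tau'}\tau-\nu\leq\frac{\tau'}\tau\big(1-T(z)\big).$$
Since $z$ starts from $0$, it follows that $T(z)\leq1$ at all times. By convexity,
$$(z-1)\sum_{k<K}kb_k\leq T(z)-T(1)\leq\sum_{k\geq K}b_k,$$
and hence $z\leq1+C/K$. As $z/\tau\leq e$, we obtain $\rho_k\leq Ck^{-3/2}$ for $k<K$. This gives the bound on $\xi$.

If $b\leq a<K$ and $a+b\geq K$, then $a\geq K/2$, and there are at most $b$ choices of $a$ for a given $b$. Thus
$$\sum_{a,b<K}(a+b)(ab)^{-3/2}\mathbf 1_{a+b\geq K}\leq CK^{-1/2}\sum_{b<K}b^{-1/2}\leq C,$$
which gives the bound on $\sigma$. The pairs with $a,b\in[\frac K2,\frac K2+\frac K{80}]$ satisfy $a+b\in I_0^\circ$ and contribute at least $c$ to this sum. This proves $\sigma^\circ\geq c\sigma$ when $z=1$. In general each term is multiplied by $z^{a+b}$. For $z<1$ this can only increase the share of $I_0^\circ$, which is an initial segment of $[K,2K)$. For $z>1$ the factor lies between $1$ and $C$.
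\end{proof}

\subsection{Two Lyapunov functions}

The first function measures how much mass is frozen. It cannot be linear in $\rho$, because freezing requires two windows to be occupied at once. We take a maximum of linear functions.

Fix a finite $J$ and $\omega=(\omega_j)_{0\leq j<J}\in\{1,2\}^J$. We define a weight $f_\omega$, equal to $0$ on the small sizes and to $2^J$ on $[K_{3J},\infty)$. For $j<J$, the value of $2^{-j}f_\omega$ on the windows is given by the following table:
$$\begin{array}{c|ccc}
&I_{3j}&I_{3j+1}&I_{3j+2}\\\hline
\omega_j=1&10&5&20\\
\omega_j=2&2&21&20
\end{array}$$
For $i\in\{3j,3j+1,3j+2\}$, in the gap between $I_i$ and $I_{i+1}$, the function $2^{-j}f_\omega$ equals $1$ up to $1.6K_i$ and then increases linearly to $21$ at $2K_i$. We set
$$\varphi_\omega(a):=af_\omega(a),\qquad V_\omega:=\langle\varphi_\omega,\rho\rangle,\qquad V:=\max_\omega V_\omega.$$
Since $2^j\leq f_\omega\leq21\cdot2^j$ on $[8^jK,8^{j+1}K)$, we have
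\begin{equation}\label{VZ}
\tfrac12Z_J\leq V\leq21Z_J.
\end{equation}

\begin{lemma}\label{lem V}
For every probability vector $\rho$, every finite $J$ and every $\omega$,
$$\A\varphi_\omega(\rho)\leq21\sigma+C_0R_JV+10K_{3J}(V-V_\omega),$$
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
We distinguish three kinds of edges.

$\bullet$ \textbf{Two small sizes.} These contribute at most $21\sigma$.

$\bullet$ \textbf{Forced edges.} Let $b\leq a$ be the sizes, so that $a$ is large. On $[a,2a]$ the function $\varphi_\omega$ has only downward jumps, and its slope is at most $Cf_\omega(a)$. Moreover $\Delta\varphi_\omega(a,b)=0$ if $b\geq K_{3J}$. Hence $\Delta\varphi_\omega(a,b)\leq Cf_\omega(a)(b\wedge K_{3J})$. By Lemma \ref{lem forced}, the total contribution is at most $C_0R_JV$.

$\bullet$ \textbf{Admissible pairs of large sizes.} The windows of index at least $3J$ contribute $0$. Fix $j<J$. Two sizes in $I_{3j+2}$ give a non-positive contribution, since $f_\omega\leq20\cdot2^j$ on $I_{3j+3}$.

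Write $A:=v_{3j}$ and $B:=v_{3j+1}$. The remaining pairs lie both in $I_{3j}$, or in $I_{3j}$ and $I_{3j+1}$, or both in $I_{3j+1}$. They are selected with probabilities $(1+\pi)A^2$, $2(1+\pi)AB$ and $(1+\pi)B^2$ respectively. In the mixed case the new size has weight $2^j$, by \eqref{windows}. Their total contribution is therefore at most $(1+\pi)2^jK_{3j}$ times
\begin{align*}
-10A^2-34AB+63B^2&\leq32B(2B-A)&&\text{if }\omega_j=1,\\
40A^2-82AB-4B^2&\leq40A(A-2B)&&\text{if }\omega_j=2.
\end{align*}
On the other hand, $(2A+21B)-(10A+5B)=8(2B-A)$. It follows that $V-V_\omega=\sum_{j<J}2^jd_j$, where $d_j:=8(2B-A)_+$ if $\omega_j=1$ and $d_j:=8(A-2B)_+$ if $\omega_j=2$. In both cases the quantity displayed above is at most $5d_j$. Summing over $j$ and using $1+\pi\leq2$ gives the last term of the lemma.
\end{proof}

The second function measures how much mass survives. Put
$$(h_{3j},h_{3j+1},h_{3j+2}):=7^j\,(1,2,6).$$
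Since $7<8$, we have
\begin{equation}\label{sum h}
\sum_{i\geq0}(i+1)^4\frac{h_i}{K_i}\leq\frac CK.
\end{equation}
Let $\psi$ vanish outside the windows. On $I_i$, let $\psi(a):=h_ia$ on the core $I_i^\circ$, and let $\psi$ then decrease linearly to $0$ at the right end of $I_i$. We set $H(t):=\langle\psi,\rho(t)\rangle$, which is finite for $t<\tb$.

\begin{lemma}\label{lem H}
For all $t<\tb$ we have $H'\geq\sigma^\circ+cKH^2-CR^2/K$.
\end{lemma}

\begin{proof}
Pairs of small sizes contribute at least $\sigma^\circ$ to $\A\psi$.

We have $\psi(a)\leq h_ia$ on $I_i$, and two sizes in $I_i$ add up to a size in the core of $I_{i+1}$. So the admissible pairs in $I_{3j}\cup I_{3j+1}\cup I_{3j+2}$ contribute at least
$$(1+\pi)7^jK_{3j}\big(2v_{3j}^2-10.5\,v_{3j}v_{3j+1}+16v_{3j+1}^2+8v_{3j+2}^2\big).$$
This quadratic form is positive definite, since $10.5^2<128$. Summing over $j$ gives at least $cQ$, where $Q:=\sum_ih_iK_iv_i^2$.

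For the forced edges, let $w(a):=(i+1)^2h_i$ on $I_i$, and $w(a):=0$ outside the windows. As $\eta_i-\eta_{i-1}\geq c(i+1)^{-2}$, the function $\psi\mathbf 1_{I_i}$ is $C(i+1)^2h_i$-Lipschitz on $[K_i,\infty)$. Hence, for $b\leq a$, we have $\psi(a)-\psi(a+b)\leq Cw(a)b$ and $\psi(b)\leq w(b)b$. By Lemma \ref{lem forced} with $J=\infty$, the forced edges contribute at least $-CR\sum_i(i+1)^2h_iv_i$.

By the Cauchy--Schwarz inequality and \eqref{sum h},
$$H\leq\sum_i(i+1)^2h_iv_i\leq C\sqrt{Q/K}.$$
We conclude that
$$H'\geq\sigma^\circ+cQ-CR\sqrt{Q/K}\geq\sigma^\circ+\tfrac c2Q-C'R^2/K,$$
and the result follows from $Q\geq c'KH^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm false}}

We first compare the two differential inequalities. The function $H$ explodes before the forced edges have had time to act on $Z$.

\begin{proposition}\label{prop Z}
If $K$ is large enough, then $\sup_{t<\tb}Z(t)<\infty$.
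\end{proposition}

\begin{proof}
For fixed $J$, the function $V(t)$ is a maximum of finitely many continuously differentiable functions. Its right derivative is thus $\A\varphi_\omega(\rho(t))$ for some maximizing $\omega$, and Lemma \ref{lem V} bounds it by $21\sigma+C_0RV$. Put
$$\Sigma(t):=\int_0^t\sigma\qquad\text{and}\qquad\Gamma(t):=C_0\int_0^tR.$$
Since $V(0)=0$, Gr\"onwall's lemma and \eqref{VZ} give, after letting $J\to\infty$,
\begin{equation}\label{gronwall}
Z(t)\leq42\,\Sigma(t)e^{\Gamma(t)}.
\end{equation}
As $\sigma$ is bounded, it suffices to prove that $\Gamma\leq1$ on $[0,\tb)$. By \eqref{gronwall} and the bound $\xi\leq C\sqrt K$, there is an absolute constant $C_1$ such that, for every $x>0$,
\begin{equation}\label{bootstrap}
\Gamma(t)\leq1\ \text{ and }\ \Sigma(t)\leq x/\sqrt K\quad\Longrightarrow\quad R(t)\leq C_1(x+x^3).
\end{equation}
By Lemmas \ref{lem small} and \ref{lem H}, there is also an absolute constant $c_1>0$ such that
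\begin{equation}\label{riccati}
H'\geq c_1\sigma+c_1KH^2-CR^2/K.
\end{equation}

Fix $\lambda>0$ with $C_0C_1(\lambda+\lambda^3)\leq1/2$, and let $t_1:=\sup\{t<\tb:\Sigma(t)\leq\lambda/\sqrt K\}$. Since $\tb\leq1$, \eqref{bootstrap} and the continuity of $\Gamma$ show that $\Gamma\leq1/2$ and $R\leq C$ on $[0,t_1)$. If $t_1=\tb$ we are done. Otherwise, integrating \eqref{riccati} gives, for $K$ large,
$$H(t_1)\geq\frac{c_1\lambda}{\sqrt K}-\frac CK\geq\frac{c_1\lambda}{2\sqrt K}.$$

Let $D:=5/(c_1^2\lambda)$ and $t_2:=\min(\tb,t_1+D/\sqrt K)$. On $[t_1,t_2)$ we have $\Sigma\leq(\lambda+CD)/\sqrt K$, by Lemma \ref{lem small}. So by \eqref{bootstrap}, $R$ is bounded by an absolute constant on this interval as long as $\Gamma\leq1$. The interval has length at most $D/\sqrt K$, so for $K$ large $\Gamma$ stays below $1$ on all of $[0,t_2)$.

It remains to see that $t_2=\tb$. On $[t_1,t_2)$ the last term of \eqref{riccati} is $O(1/K)$, whereas $KH(t_1)^2\geq c_1^2\lambda^2/4$. For $K$ large, $H$ is therefore increasing on this interval and satisfies $H'\geq\frac12c_1KH^2$. Since $H$ is finite there,
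$$t_2-t_1\leq\frac2{c_1KH(t_1)}\leq\frac4{c_1^2\lambda\sqrt K}<\frac D{\sqrt K}.$$
Hence $t_2=\tb$.
\end{proof}

We now fix such a $K$. Theorem \ref{thm RW} gives no limit beyond $\tb$, so we return to the finite process and use the compensator.

\begin{proof}[Proof of Theorem \ref{thm false}]
Let $x:=21\sup_{t<\tb}Z(t)$. Every probability vector satisfies $\sigma\leq4K$ and $\xi\leq K$. By \eqref{VZ} and Lemma \ref{lem V}, there is thus a constant $F>1/\tb$, \textit{independent of $J$}, such that
\begin{equation}\label{local drift}
V\leq x+3\quad\Longrightarrow\quad\A\varphi_\omega\leq F+10K_{3J}(V-V_\omega)\ \text{ for all }\omega.
\end{equation}
Set $\delta:=1/(2F)$. Fix $J$, and write $V^n(t)$ and $V^n_\omega(t)$ for the values of $V$ and $V_\omega$ at $\rho^n(t)$. They change by at most $C_J/n$ at each step, for a constant $C_J$ depending on $J$ and $K$. In what follows, $o(1)$ denotes a term which tends to $0$ in probability. By Theorem \ref{thm RW} and \eqref{VZ}, we have $V^n(\tb-\delta)\leq x+o(1)$.

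Cut $[\tb-\delta,\tb+\delta]$ into finitely many intervals of equal length $h$, where $h$ is so small that $C_Jh\leq1/2$ and $40K_{3J}C_Jh\delta\leq1/2$. Let $[u,u+h]$ be one of them, and suppose that $V^n(u)\leq x+2$. Choose $\omega$ with $V^n(u+h)=V^n_\omega(u+h)$. Throughout the interval,
$$V^n\leq x+3\qquad\text{and}\qquad V^n-V^n_\omega\leq2C_Jh+o(1).$$
The approximation \eqref{compensator} holds simultaneously for the $2^J$ functions $\varphi_\omega$, so we may apply it to this random $\omega$. With \eqref{local drift}, it gives
$$V^n(u+h)-V^n(u)\leq V_\omega^n(u+h)-V_\omega^n(u)\leq h\big(F+20K_{3J}C_Jh\big)+o(1).$$
Over all the intervals these bounds add up to at most $3/2+o(1)$. By induction, whp $V^n\leq x+2$ at all their endpoints, and in particular at time $\tb+\delta$. Since $f_\omega=2^J$ on $[8^JK,\infty)$, we obtain
$$N_{\geq8^JK}(\tb+\delta)\leq(x+2)2^{-J}n\qquad\text{whp}.$$
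Neither $x$ nor $\delta$ depends on $J$, so the first claim of the theorem follows. The second is a consequence of $L\leq\max(k,N_{\geq k})$ and Theorem \ref{thm RW}.
\end{proof}

\section{Applications}\label{sec appli}

We first come back to reluctant rules. For the rule of \cite{CDGM} with $\ell=4$, the scaling relations proposed there predict that $y_k$ decays with an exponent smaller than $1/3$. We prove such a bound along a subsequence, for all reluctant rules, together with polynomial bounds on the susceptibility.

\begin{corollary}\label{cor exponents}
For every reluctant rule there exist $c,C>0$ such that
$$\frac c{\tb-t}\leq s(t)\leq\frac C{(\tb-t)^C}\qquad\text{for all }t<\tb,$$
and $y_k\geq k^{-\frac1{\ell-1}+c}$ for infinitely many $k$.
\end{corollary}

\begin{proof}
The lower bound on $s$ follows from $s'\leq\ell^2s^2$ and $s(t)\to\infty$. There is no giant component before $\tb$, so Lemma \ref{lem keg} implies $\Lambda(t)\leq2^{\ell+2}/(\tb-t)$. The upper bound on $s$ then follows from Proposition \ref{prop reluctant}.

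The same proposition gives $C\int_0^t\Lambda(u)\,du\geq\log s(t)\geq\log\frac c{\tb-t}$. Hence $\Lambda(t)\geq c'/(\tb-t)$ along a sequence of times tending to $\tb$. At such a time, let $k$ achieve the supremum defining $\Lambda(t)$. Then $k\geq\Lambda(t)$, so $k$ tends to infinity along the sequence. Moreover $1\leq\Lambda(t)\leq k(s(t)/k)^{\ell-1}$ and $\ell\geq3$, so that
$$k\leq s(t)^{\ell-1}\leq C'(\tb-t)^{-C'}.$$
Therefore $ky_k^{\ell-1}\geq\Lambda(t)\geq c''k^{1/C'}$, which proves the last claim.
\end{proof}

Our second application concerns Smoluchowski's coagulation equation with a symmetric kernel $\mathcal K$:
\begin{equation}\label{smol}
u_k'=\frac12\sum_{i=1}^{k-1}\mathcal K(i,k-i)u_iu_{k-i}-u_k\sum_{j\geq1}\mathcal K(k,j)u_j,\qquad u_k(0)=\mathbf 1_{k=1}.
\end{equation}
\textit{Gelation} means that the mass $\sum_kku_k$ drops below $1$. It is commonly identified with the divergence of the second moment $\sum_kk^2u_k$ (see \cite{AldousSurvey} for a survey). In this equation no edge is ever forced, so freezing separates the two phenomena for all time.

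\begin{corollary}
Let $\mathcal K(a,b):=2ab$ if $(a,b)$ is admissible, and $\mathcal K(a,b):=0$ otherwise. Every non-negative solution of \eqref{smol} on $[0,\infty)$ has mass $1$ at all times, and its second moment is infinite after a finite time.
\end{corollary}

\begin{proof}
Each size belongs to finitely many admissible pairs, so all the sums in \eqref{smol} are finite. (Solutions exist, by truncation and the Arzel\`a--Ascoli theorem.) Put $\rho_k:=ku_k$. For $\varphi$ with finite support,
$$\frac d{dt}\langle\varphi,\rho\rangle=\sum_{(a,b)\text{ admissible}}\rho_a\rho_b\,\Delta\varphi(a,b).$$
This is the drift of Section \ref{sec false} with $\pi=0$ and without forced edges. In particular each partial sum $\sum_{k<M}\rho_k$ is non-increasing.

Define $V$ as before, giving the weight $2^J$ to the whole of $1-\sum_{k<K_{3J}}\rho_k$. The computation of Lemma \ref{lem V} then yields $V(t)\leq21\int_0^t\sigma\leq21$. Hence $1-\sum_{k<K_{3J}}\rho_k(t)\leq21\cdot2^{-J}$ for all $J$, and the mass is conserved.

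It follows that the second moment $\sum_kk\rho_k$ is non-decreasing. Suppose that it is finite at all times. Then $v_i=O(1/K_i)$ locally uniformly in $t$. By \eqref{sum h}, $H$ is finite and the identity above extends to $\psi$. The computation of Lemma \ref{lem H} gives $H'\geq\sigma^\circ+cKH^2$. For $t>0$ every small size has positive mass, so $\sigma^\circ>0$. Thus $H$ explodes in finite time, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS} D.~Achlioptas, R.~M. D'Souza, and J.~Spencer. Explosive percolation in random networks. {\em Science}, 323:1453--1455, 2009.

\bibitem{AldousSurvey} D.~Aldous. Deterministic and stochastic models for coalescence (aggregation and coagulation): a review of the mean-field theory for probabilists. {\em Bernoulli}, 5:3--48, 1999.

\bibitem{AldousFrozen} D.~Aldous. The percolation process on a tree where infinite clusters are frozen. {\em Math. Proc. Camb. Philos. Soc.}, 128:465--477, 2000.

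\bibitem{BF} T.~Bohman and A.~Frieze. Avoiding a giant component. {\em Random Struct. Algorithms}, 19:75--85, 2001.

\bibitem{BK} T.~Bohman and D.~Kravitz. Creating a giant component. {\em Comb. Probab. Comput.}, 15:489--511, 2006.

\bibitem{BW} E.~Buffet and R.~F. Werner. A counter-example in coagulation theory. {\em J. Math. Phys.}, 32:2276--2278, 1991.

\bibitem{CC} A.~Contat and N.~Curien. Parking on Cayley trees and frozen Erd\H{o}s--R\'enyi. {\em Ann. Probab.}, 51:1993--2055, 2023.

\bibitem{CDGM} R.~A. da~Costa, S.~N. Dorogovtsev, A.~V. Goltsev, and J.~F.~F. Mendes. Explosive percolation transition is actually continuous. {\em Phys. Rev. Lett.}, 105:255701, 2010.

\bibitem{DM} R.~M. D'Souza and M.~Mitzenmacher. Local cluster aggregation models of explosive percolation. {\em Phys. Rev. Lett.}, 104:195702, 2010.

\bibitem{FL} E.~J. Friedman and A.~S. Landsberg. Construction and analysis of random networks with explosive percolation. {\em Phys. Rev. Lett.}, 103:255701, 2009.

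\bibitem{KP} N.~H. Katz and N.~Pavlovi\'c. Finite time blow-up for a dyadic model of the Euler equations. {\em Trans. Am. Math. Soc.}, 357:695--708, 2005.

\bibitem{Leyvraz} F.~Leyvraz. Existence and properties of post-gel solutions for the kinetic equations of coagulation. {\em J. Phys. A}, 16:2861--2873, 1983.

\bibitem{MN} M.~Merle and R.~Normand. Self-organized criticality in a discrete model for Smoluchowski's equation. Preprint, 2014.

\bibitem{Rath} B.~R\'ath. Mean field frozen percolation. {\em J. Stat. Phys.}, 137:459--499, 2009.

\bibitem{RSY} B.~R\'ath, M.~Sz\H{o}ke, and D.~Yeo. The window process of slightly subcritical frozen percolation. arXiv:2610.37320, 2026.

\bibitem{RWcont} O.~Riordan and L.~Warnke. Achlioptas process phase transitions are continuous. {\em Ann. Appl. Probab.}, 22:1450--1464, 2012.

\bibitem{RWsub} O.~Riordan and L.~Warnke. The evolution of subcritical Achlioptas processes. {\em Random Struct. Algorithms}, 47:174--203, 2015.

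\bibitem{RWbounded} O.~Riordan and L.~Warnke. The phase transition in bounded-size Achlioptas processes. arXiv:1704.08714, 2017.

\bibitem{SW} J.~Spencer and N.~Wormald. Birth control for giants. {\em Combinatorica}, 27:587--628, 2007.

\bibitem{Viau} V.~Viau. Near critical asymptotics in the Frozen Erd\H{o}s--R\'enyi. arXiv:2405.08664, 2024.

\end{thebibliography}

\end{document}
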